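# Inverting and factoring integer matrices in cubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse and the triangular factors of an $n\times n$ matrix of $L$-bit integers take about $n^3L$ bits to write down. Algorithms of matching cost have been known for inverting well-conditioned matrices, while the general bound has remained about $n^{\omega+1}L$. We give a deterministic algorithm that performs exact Gaussian elimination and inversion on every integer matrix in $\tilde O(n^3L)$ bit operations. It rests on a data structure that absorbs a rank-one change, and solves a linear system exactly, in $\tilde O(n^2L)$ amortized time. The obstacle is that each change makes a compact description of the inverse redundant. We remove the redundancy by carrying a Pareto-front update for persistence decompositions over to finite abelian groups.

## 1 Introduction

Gaussian elimination uses $O(n^3)$ arithmetic operations, but over the rationals this count hides the growth of the numbers. If the input entries have $L$ bits, the intermediate entries are ratios of minors and have about $nL$ bits. The fraction-free methods of Edmonds [10] and Bareiss [3] therefore take $\tilde O(n^4L)$ bit operations. Chinese remaindering and fast matrix multiplication lower this to $(n^{\omega+1}L)^{1+o(1)}$, where the recent bound $\omega\le 9/4$ [1, 17] gives the exponent $3.25$. The output, however, has only $\tilde O(n^3L)$ bits.

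For inverting matrices of polynomials, the corresponding gap is closed. Jeannerod and Villard [15] treated generic inputs, Storjohann [20] all inputs, and Zhou, Labahn and Storjohann [21] removed the randomness. For integers, the closest result is Storjohann's Las Vegas algorithm [20], which inverts $A$ in $(n^3(L+\log\kappa))^{1+o(1)}$ bit operations, where $\kappa$ is the condition number. Since $\log\kappa$ can be of order $nL$, its worst case is quartic. To our knowledge, it has been open whether all integer matrices can be inverted in essentially cubic time, and likewise whether their triangular factors can be computed in that time.

In this paper, we answer both questions with a deterministic $\tilde O(n^3L)$ algorithm, which is optimal up to logarithmic factors and uses no fast matrix multiplication. The bound also covers reduced echelon forms and exact Gram–Schmidt orthogonalization. We view elimination as $n$ rank-one updates interleaved with linear solves, and we perform each in $\tilde O(n^2L)$ amortized time. This also gives exact simplex pivots at that cost.

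Why do existing update methods not suffice? Updating an explicit inverse or an exact LU factorization [11] touches $n^2$ long numbers. Running a dynamic inverse algorithm for fields [7] modulo enough primes is slower than solving each system afresh, which costs $(n^\omega L)^{1+o(1)}$ [19]. Algorithms that update the Frobenius form [6, 12] count field operations and do not control the size of integers.

We instead store the inverse in two compressed parts: its value modulo the integers, and a rough real approximation. For the first part we borrow the central idea of Dey, Hou and Morozov [8]. To remove a cell from an $R=DV$ decomposition, they confine the references to it to a Pareto front and then add neighboring columns along the front, so that each column inherits its neighbor's pivot. Section 4 does the same for a sum of cyclic groups, with divisibility in place of the order on indices. Section 5 maintains the second part, which removes the dependence on the condition number.

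## 2 Background

**Cost model.** Time means bit operations, logarithms are binary, and $\tilde O$ hides factors polylogarithmic in the dimensions and bit lengths. Multiplication, division, integer square roots and extended gcds of $\beta$-bit integers take $\tilde O(\beta)$ time [13]. A *$\beta$-bit dyadic number* is an integer multiple of $2^{-\beta}$ of absolute value at most $2^\beta$. Throughout, $L\ge1$ is an integer and
$$\ell=L+\lceil\log n\rceil+20,\qquad B=n\ell .$$

**Matrix notations.** We write $A[I,J]$ for a submatrix, with a dot standing for all indices. The spectral norm is $\|A\|$. The $k$-th largest singular value is $\sigma_k(A)$, taken to be zero when $k$ exceeds a dimension of $A$. The symbol $\preceq$ is the positive semidefinite order. For rational matrices, $Z\equiv Z'$ means that $Z-Z'$ is integral.

### 2.1 Update operations

We maintain a nonsingular integer $n\times n$ matrix $A$ under two operations.

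*Solve:* given $z\in\mathbb Z^n$, return $A^{-1}z$ or $A^{-\mathsf T}z$ exactly.

*Update:* given $a,b\in\mathbb Z^n$, replace $A$ by $A^*=A+ab^{\mathsf T}$, which must be nonsingular.

All entries of $A,A^*,a,b,z$ have absolute value at most $2^L$. Until Section 6, we start from $A=I$ and allow at most $2n$ updates.

Let $H=A^{-1}$ and $\Delta=|\det A|$. Since $\|A\|\le2^\ell$, we have $1\le\Delta\le2^B$. The singular values of $H$ are at least $2^{-\ell}$ and their product is at most $1$. The product of the largest $k$ is thus at most $2^B$, and so
$$\sigma_k(H)\le 2^{B/k}\qquad\text{for all }k\ge1. \tag{1}$$

### 2.2 Two descriptions of the inverse

**Residue forms.** A *residue form* of a rational matrix $Z$ is a triple $(S,X,Y)$. Here $S=\operatorname{diag}(s_1,\dots,s_m)$ holds positive integers with $s_1\mid\cdots\mid s_m$, and $X,Y$ are integer matrices with columns $x_j,y_j$, such that
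$$Z\equiv XS^{-1}Y^{\mathsf T}=\sum_{j=1}^m \frac{x_jy_j^{\mathsf T}}{s_j}.$$
We store $x_j$ and $y_j$ reduced modulo $s_j$. Exchanging $X$ and $Y$ gives a form of $Z^{\mathsf T}$. For $Z=H$, this is Storjohann's outer product adjoint formula [20]; see also [5].

The *volume* of a form is $s_1\cdots s_m$. The *order* $\operatorname{ord}(w)$ of $w\in\mathbb Z^m$ is its order in $\bigoplus_j\mathbb Z/s_j$, which is the least common denominator of the fractions $w_j/s_j$. We call $w$ a *relation* if $XS^{-1}w\equiv0$.

**Invariants.** Besides $A$ and $\det A$, we store the following.

- **(F)** A residue form of $H$ with volume $\Delta$, where $m\le 2n$ is the number of updates so far.
- **(R)** A matrix $\hat H=I+\sum_iP_iQ_i^{\mathsf T}$ with $O(\log n)$ terms and $\|\hat H-H\|\le2^{-\ell-2}$. The factors $P_i,Q_i$ have $\rho_i$ columns of $\beta_i$-bit dyadic numbers, where $\beta_i\ge\ell$ and $\rho_i\beta_i=\tilde O(B)$.

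For $A=I$, both sums are empty.

## 3 Easy operations

**Solve.** We first find $Hz$ modulo the integers. Put $s_0=1$ and $f_0=0$, and for $j=1,\dots,m$ compute
$$f_j=\big((s_j/s_{j-1})f_{j-1}+(y_j^{\mathsf T}z)\,x_j\big)\bmod s_j .$$
Then $f=f_m/s_m$ satisfies $f\equiv Hz$. Step $j$ takes $\tilde O(n(\ell+\log s_j))$ time, for a total of $\tilde O(nB)$.

Next we evaluate $\hat Hz$ from its factors, also in $\tilde O(nB)$ time. Since $\|z\|\le2^\ell$, each entry is within $1/4$ of the corresponding entry of $Hz$. Rounding $\hat Hz-f$ to the nearest integer vector therefore gives $Hz-f$ exactly. The transposed system is symmetric.

**Proposition 1.** *Given (F) and (R), a solve takes $\tilde O(nB)$ time.*

**The change in the inverse.** An update begins with two solves, which give
$$p=Ha,\qquad r=H^{\mathsf T}b,\qquad \theta=1+b^{\mathsf T}p=\det A^*/\det A .$$
By the Sherman–Morrison formula, the new inverse is
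$$H^*=H-pr^{\mathsf T}/\theta. \tag{2}$$

**Remark 2.** The correction in (2) is known exactly. An error already present in $\hat H$ is thus carried forward but never amplified, however ill-conditioned $A$ is.

## 4 Updating the residue form

### 4.1 Changes to the form

Let $\Delta^*=|\det A^*|$ and let $e$ be the sign of $\theta$, so that $\theta=e\Delta^*/\Delta$. The vectors $\Delta p$ and $\Delta r$ are integral, and all $s_j$ divide $\Delta$. By (2), appending
$$s_{m+1}=\Delta\Delta^*,\qquad x_{m+1}=-e\Delta p,\qquad y_{m+1}=\Delta r$$
to $(S,X,Y)$ gives a residue form $(\bar S,\bar X,\bar Y)$ of $H^*$. Its volume is $\Delta^2\Delta^*$, which is too large by a factor $\Delta^2$. Two vectors in $\mathbb Z^{m+1}$ account for the excess:
$$w=(Y^{\mathsf T}a,\ e\Delta^*),\qquad v=(X^{\mathsf T}b,\ -\Delta^*).$$
In both, the last coordinate divided by $s_{m+1}$ is $\pm1/\Delta$, and the other fractions have denominators dividing $\Delta$. Direct substitution gives
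$$\bar X\bar S^{-1}w\equiv Ha-p,\qquad \bar Y\bar S^{-1}v\equiv H^{\mathsf T}b-r,\qquad v^{\mathsf T}\bar S^{-1}w\equiv b^{\mathsf T}Ha-\theta .$$
The right-hand sides are $0$, $0$ and $-1$.

**Observation 3.** *Both $w$ and $v$ have order $\Delta$, and $\bar X\bar S^{-1}w$, $\bar Y\bar S^{-1}v$ and $v^{\mathsf T}\bar S^{-1}w$ are integral.*

### 4.2 Contracting a relation

In this subsection, $(S,X,Y)$ is any residue form with $m$ moduli, where $X$ and $Y$ have $O(n)$ rows. We are given a relation $w$ with $0\le w_j<s_j$, and we divide the volume by $\operatorname{ord}(w)$.

We use the following standard operation [18].

**Proposition 4.** *Given integers $\alpha,\alpha'$ and $s\ge1$, one can find in quasi-linear time an integer $1\le\mu\le s$ with $\gcd(\alpha+\mu\alpha',s)=\gcd(\alpha,\alpha',s)$.*

*Proof.* After dividing out, assume $\gcd(\alpha,\alpha',s)=1$. Let $\mu$ be the largest divisor of $s$ coprime to $\alpha$. It equals $s/\gcd(\alpha^N\bmod s,\,s)$, where $N$ is the least power of two exceeding $\log s+1$. Every prime factor of $s$ divides exactly one of $\alpha$ and $\mu\alpha'$. ∎

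The following three moves preserve $XS^{-1}Y^{\mathsf T}$ modulo the integers. In them, $t_j=s_{j+1}/s_j$, $\mu$ is an integer, and $\nu$ is a unit modulo $s_j$.

- *Down:* add $\mu y_{j+1}$ to $y_j$, and subtract $\mu t_jx_j$ from $x_{j+1}$.
- *Up:* add $\mu t_jy_j$ to $y_{j+1}$, and subtract $\mu x_{j+1}$ from $x_j$.
- *Scale:* multiply $y_j$ by $\nu^{-1}\bmod s_j$, and $x_j$ by $\nu$.

Each move acts on the rows of $Y$ by an automorphism of $\bigoplus_j\mathbb Z/s_j$. We carry $w$ along as an extra row of $Y$, so it remains a relation of the same order. For the current $w$, put
$$d_j=\gcd(w_j,s_j),\qquad q_j=s_j/d_j .$$

**Step I.** The pairs $(d_j,q_j)$ play the role of the column indices and pivots in [8], where dominated columns are cleared. Here an index may be dominated at one prime and not at another, and we cannot afford to factor. We therefore move every index onto the front, for all primes at once.

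- *Step I.1.* For $j=m-1,\dots,1$, make a down move, choosing $\mu$ by Proposition 4, so that $d_j$ becomes $\gcd(w_j,w_{j+1},s_j)$. This number divides $d_{j+1}$. At the end, $d_1\mid\cdots\mid d_m$.
- *Step I.2.* For $j=1,\dots,m-1$, make an up move so that $d_{j+1}$ becomes
$$\gcd(w_{j+1},t_jw_j,s_{j+1})=\gcd(d_{j+1},t_jd_j).$$
The current $d_j$ divides its own value after Step I.1, so it divides both arguments on the right. Hence $d_j\mid d_{j+1}$ still holds. In addition $d_{j+1}\mid t_jd_j$, which says that $q_j\mid q_{j+1}$.
- *Step I.3.* For each $j$, the numbers $w_j/d_j$ and $q_j$ are coprime. Proposition 4 gives a unit $\nu=w_j/d_j+\mu q_j$ modulo $s_j$, and $\nu d_j=w_j$ modulo $s_j$. Make the scale move with this $\nu$.

**Observation 5.** *After Step I, $w_j=d_j$ modulo $s_j$ for every $j$, and*
$$d_1\mid\cdots\mid d_m,\qquad q_1\mid\cdots\mid q_m=\operatorname{ord}(w).$$
*In particular, $\sum_jx_j/q_j$ is integral.*

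**Step II.** We now combine neighbors along the front. Put $d_0=q_0=1$, $y_0=0$ and $\xi_j=\sum_{i\ge j}x_i/q_i$. Define
$$s'_j=d_jq_{j-1},\qquad y'_j=y_j-\frac{d_j}{d_{j-1}}\,y_{j-1},\qquad x'_j=q_{j-1}\xi_j. \tag{3}$$
Thus each index keeps its own $d_j$ and inherits the $q$ of its neighbor.

**Proposition 6.** *The triple $(S',X',Y')$ is a residue form of the same matrix, and its volume is the old volume divided by $\operatorname{ord}(w)$. Each row of $X'$ has the same order with respect to $S'$ as the corresponding row of the original $X$ had with respect to $S$.*

*Proof.* By Observation 5, the $s'_j$ form a divisibility chain with product $s_1\cdots s_m/q_m$. The vector $\xi_1$ is integral and $\xi_j=\xi_1-\sum_{i<j}x_i/q_i$, so $x'_j$ is integral. Summation by parts gives
$$\sum_j\frac{x_jy_j^{\mathsf T}}{s_j}=\sum_j(\xi_j-\xi_{j+1})\frac{y_j^{\mathsf T}}{d_j}=\sum_j\xi_j\Big(\frac{y_j}{d_j}-\frac{y_{j-1}}{d_{j-1}}\Big)^{\mathsf T}=\sum_j\frac{x'_j\,{y'_j}^{\mathsf T}}{s'_j}.$$

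Now let $v$ be a row of the original $X$, and let $v'$ be the corresponding row of $X'$. The order of $v$ is the number of values modulo $1$ taken by $v^{\mathsf T}S^{-1}z$ for $z\in\mathbb Z^m$. Steps I and II compute $S'$ and $X'$ without reading $Y$, and they are valid for every $Y$. Treating $z$ as a row of $Y$, we obtain a $z'$ with
$$v^{\mathsf T}S^{-1}z\equiv {v'}^{\mathsf T}{S'}^{-1}z' .$$
The map $z\mapsto z'$ is onto $\bigoplus_j\mathbb Z/s'_j$. Indeed, Step I is an automorphism. The formula for $y'_j$ is unit triangular, and it respects the moduli because $s'_j\mid s_j$ and $s'_j=(d_j/d_{j-1})s_{j-1}$. So the two sets of values agree. ∎

**Summary.** We do not form the $\xi_j$, which may be long. Starting from $x'_{m+1}=0$, we compute for decreasing $j$
$$x'_j=\frac{x_j+x'_{j+1}}{q_j/q_{j-1}}\bmod s'_j .$$
Changing $x'_{j+1}$ by a multiple of $s'_{j+1}=d_{j+1}q_j$ changes the quotient by a multiple of $d_{j+1}q_{j-1}$, and hence of $s'_j$. So the divisions remain exact and the residues are correct.

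In the whole contraction, each pair of neighbors $j,j+1$ takes part in $O(1)$ vector operations and calls to Proposition 4, on numbers of $O(1+\log s_{j+1})$ bits. The time is therefore $\tilde O\big(n(m+\log(s_1\cdots s_m))\big)$.

### 4.3 The two contractions

We return to the form of Section 4.1 and append $v^{\mathsf T}$ to $\bar X$ as a last row. By Observation 3, the result is a form of $H^*$ with a zero row appended, and $w$ is a relation for it. Contracting $w$ gives a form $(S',X',Y')$ of volume $\Delta\Delta^*$.

By Proposition 6, the last row $v'$ of $X'$ has order $\Delta$. Since the last row of the represented matrix is zero, $Y'{S'}^{-1}v'\equiv0$. We delete this row from $X'$ and exchange $X'$ with $Y'$. Now $v'$ is a relation. We contract it and exchange back. The result is a form of $H^*$ with $m+1$ moduli and volume $\Delta^*$.

All volumes involved are at most $2^{3B}$, and $v,w$ are computed in $\tilde O(nB)$ time. This proves the following.

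**Theorem 7.** *Given $p$, $r$ and $\theta$, invariant (F) can be restored in $\tilde O(nB)$ time.*

## 5 Updating the approximation

Each correction in (2) needs $O(B)$ bits per entry, so we cannot keep all of them. By (1), however, at most about $k$ directions of $H$ need more than $B/k$ bits. We arrange the terms in levels of growing width and falling precision, and periodically pass the small part of a level to the next one. The schedule is the logarithmic method of Bentley and Saxe [4]. Periodic truncation of a low-rank buffer is familiar from matrix sketching [16], but here the truncated part is retained.

### 5.1 Splitting one level

We need a fixed-point version of pivoted Cholesky factorization (compare [14]). It is proved in Appendix A.

**Proposition 8.** *Let $K$ be a symmetric $\rho\times\rho$ matrix of $O(\gamma)$-bit dyadic numbers, where $\gamma\ge1+\log\rho$ is an integer and $K\succeq2^{1-\gamma}I$. In $\tilde O(\rho^3\gamma)$ time, one can compute a $\rho\times\rho$ matrix $C$ of $O(\gamma)$-bit dyadic numbers such that:*

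1. *$\|CC^{\mathsf T}-K\|\le2^{-\gamma}$;*
2. *for $1\le t<\rho$, the columns of $C$ after the $t$-th form a matrix of squared norm at most $16\rho^2(\lambda_1\cdots\lambda_t)^{1/t}$, where $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $CC^{\mathsf T}$.*

*In the same time, $C^{-1}$ can be approximated to any prescribed error $2^{-O(\gamma)}$.*

Let $G=PQ^{\mathsf T}$, where $P,Q$ are $n\times\rho$ matrices of $\beta$-bit dyadic numbers. We are given an integer $k\ge1$ and a power of two $\tau$ such that
$$\|P\|,\|Q\|\le2^\beta,\qquad 16\rho\le2^\beta,\qquad 1\le\tau\le2^\beta,\qquad \sigma_{k+1}(G)\le\tau. \tag{4}$$
We split $G$ into a narrow part and a small part.

**Step 1: balance the factors.** Apply Proposition 8 to $Q^{\mathsf T}Q+2^{1-\gamma}I$ with $\gamma=2\beta+2$. Then
$$Q^{\mathsf T}Q\preceq CC^{\mathsf T}\preceq Q^{\mathsf T}Q+2^{-2\beta}I .$$
It follows that $\|QC^{-\mathsf T}\|\le1$, and that $U=PC$ satisfies $UU^{\mathsf T}\preceq GG^{\mathsf T}+I$. Hence
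$$\|U\|\le\|G\|+1\le2^{2\beta+1},\qquad \sigma_{k+1}(U)^2\le2\tau^2 .$$
Compute $V$ within $2^{-3\beta-1}$ of $QC^{-\mathsf T}$. Then $\|V\|\le2$ and $\|UV^{\mathsf T}-G\|\le2^{-\beta}$.

**Step 2: suppress the small directions.** We use repeated squaring, as in spectral divide and conquer [2]. Let $g$ be the power of two with $8\beta\le g<16\beta$, and put
$$\Pi=I-2\tau^2(U^{\mathsf T}U+2\tau^2I)^{-1},\qquad \Phi=\Pi^g .$$
An eigenvalue $\sigma^2$ of $U^{\mathsf T}U$ gives the eigenvalue $\pi=\sigma^2/(\sigma^2+2\tau^2)$ of $\Pi$. So $0\preceq\Phi\preceq I$, and all but at most $k$ eigenvalues of $\Phi$ are at most $2^{-g}$. For $\sigma>0$ we have $\sigma(1-\pi^g)\le\min\{\sigma,\,2g\tau^2/\sigma\}$, which gives
$$\|U(I-\Phi)\|\le\sqrt{2g}\,\tau. \tag{5}$$

Use Proposition 8 to compute a symmetric approximation of $\Pi$ within $2^{-g}/g^2$. Square it $\log g$ times, rounding symmetrically to $O(\beta)$ bits. Each squaring, with its rounding, multiplies the error bound by at most $4$. This yields a symmetric $\hat\Phi$ within $2^{-g}$ of $\Phi$.

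**Step 3: truncate.** Apply Proposition 8 to $\hat\Phi+3\cdot2^{-g}I$ with $\gamma=g$, and call the output $C$ again. Then $\|CC^{\mathsf T}-\Phi\|\le5\cdot2^{-g}$. Thus $\lambda_1\le2$, and $\lambda_j\le6\cdot2^{-g}$ for $j>k$. Let $J$ consist of the first $\min\{2k,\rho\}$ columns of $C$. By item 2, which is needed only if $2k<\rho$,
$$\|JJ^{\mathsf T}-\Phi\|\le16\rho^2\sqrt{12\cdot2^{-g}}+5\cdot2^{-g}\le64\rho^22^{-g/2}\le2^{-2\beta-2}. \tag{6}$$
We output the exact products
$$P'=UJ,\qquad Q'=VJ,\qquad P''=U(I-JJ^{\mathsf T}),\qquad Q''=V .$$

**Proposition 9.** *Under (4), the split takes $\tilde O((n+\rho)\rho^2\beta)$ time. The pair $(P',Q')$ has at most $2k$ columns, the pair $(P'',Q'')$ has $\rho$ columns, and*
$$\|P'{Q'}^{\mathsf T}+P''{Q''}^{\mathsf T}-G\|\le2^{-\beta},$$
$$\|P'\|\le2(\|G\|+1),\qquad\|Q'\|\le3,\qquad\|P''\|\le7\sqrt\beta\,\tau,\qquad\|Q''\|\le2 .$$

*Proof.* The two products add up to $UV^{\mathsf T}$, and $\|J\|^2\le2$. By (5) and (6), $\|P''\|\le\sqrt{32\beta}\,\tau+1$. The other bounds follow from Step 1. The work consists of three calls to Proposition 8 and $O(\log\beta)$ matrix products, all on $O(\beta)$-bit numbers. ∎

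### 5.2 Maintaining all levels

Let $h$ be the least integer with $4^h>2n$. For $0\le i\le h$ and $u\ge1$, define
$$c_i=\lceil B/4^i\rceil,\qquad \beta_i=64c_i,\qquad \tau_{i,u}=2^{3c_i+u\ell}.$$
Since $4^h\le8n$ and $\sqrt B\le2^{\ell-10}$, we have
$$c_i\ge\ell/8>2,\qquad c_i\le4c_{i+1}\ \ (i<h),\qquad 58\sqrt{\beta_i}\le2^\ell. \tag{7}$$

Level $i$ holds a list of *blocks*, each a pair of factors. Placed side by side, they form $P_i$ and $Q_i$, and we write $G_i=P_iQ_i^{\mathsf T}$. To *store* a block at level $i$ means to round its entries to multiples of $2^{-\beta_i}$ and add it to the list. The $t$-th update proceeds as follows.

- Store $(-p/\theta,\ r)$ at level $0$.
- For each $i$ with $4^i\mid t$, in increasing order, split level $i$. The $u$-th split of this level uses $k=4^i$, $\beta=\beta_i$ and $\tau=\tau_{i,u}$. Empty the level, store $(P',Q')$ in it, and store $(P'',Q'')$ at level $i+1$.

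Level $i$ is split at most $2n/4^i$ times, so level $h$ is never split. A level holds at most one block of its own and four received blocks. The widths therefore satisfy $\rho_0\le3$ and, by induction on $i$,
$$\rho_i\le2\cdot4^i+4(2i+1)4^{i-1}=(2i+3)4^i\le48n^2. \tag{8}$$
For $i<h$ and $0\le u\le2n/4^i$, both $u\ell$ and $\ell$ are at most $2c_i$, so
$$\tau_{i,u+1}\le2^{7c_i}. \tag{9}$$

**Proposition 10.** *Every split satisfies (4), and $\|\hat H-H\|\le2^{-\ell-2}$ after every update.*

*Proof.* We prove two claims by induction over the sequence of stores and splits: every split satisfies (4), and every block stored at level $i$ has factors of norm at most $2^{29c_i}$ before rounding. A block $(-p/\theta,r)$ has factors of norm at most $2^{3B}$, by (1) and $1/|\theta|\le\Delta$. It remains to treat a split, assuming both claims for all earlier events.

*The accumulated error.* Rounding moves a factor by at most $\sqrt{n\rho_i}\,2^{-\beta_i}\le2^{2\ell-\beta_i}$. By (7), it moves the product of the two factors by at most
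$$3\cdot2^{29c_i+2\ell-64c_i}\le2^{-2\ell}.$$
A split also causes an error of at most $2^{-\beta_i}\le2^{-2\ell}$. There are at most $2n$ new blocks and $8n/3$ splits, each split followed by two stores. All errors together are thus at most $10n\,2^{-2\ell}\le2^{-\ell-2}$. By (2), they are the only difference between $\hat H$ and $H$.

*The tails.* Put $T_i=\sum_{j>i}G_j$. For $0\le i<h$, apart from the errors just counted, $T_i$ changes only when level $i$ is split. After $u\ge1$ such splits, Proposition 9 and (7) give
$$\|T_i\|\le1+14\sqrt{\beta_i}\sum_{u'\le u}\tau_{i,u'}\le29\sqrt{\beta_i}\,\tau_{i,u}\le\tfrac12\tau_{i,u+1}. \tag{10}$$
The bound $\|T_i\|\le\frac12\tau_{i,u+1}$ also holds for $u=0$.

*The next split.* Consider the $u$-th split of level $i$, with $H$ the inverse after the current update. The levels before $i$ have just been split, so $\sum_{j<i}G_j$ has rank at most $\frac23(4^i-1)$. We have
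$$G_i=H+(\hat H-H)-I-T_i-\sum_{j<i}G_j .$$
Put $k'=4^i+1-\frac23(4^i-1)$, which is at least $4^i/3$. Weyl's inequalities, (1) and (10) give
$$\sigma_{4^i+1}(G_i)\le\sigma_{k'}(H)+2+\|T_i\|\le2^{3c_i}+2+\tfrac12\tau_{i,u}\le\tau_{i,u}.$$
The other conditions in (4) follow from (7)–(9) and the bounds on the at most five blocks of the level.

*The new blocks.* We have $G_i=T_{i-1}-T_i$, where $T_{-1}=\hat H-I$ has norm at most $2^B+2$. By (7), (9) and (10), $\|G_i\|\le2^{28c_i}$. Hence $(P',Q')$ has factors of norm at most $2^{29c_i}$. The factors of $(P'',Q'')$ have norm at most $\tau_{i,u+1}\le2^{28c_{i+1}}$. This completes the induction. ∎

**Summary.** By (8), $\rho_i\beta_i=\tilde O(B)$, as (R) requires. A split of level $i$ takes $\tilde O(n\cdot16^i\cdot B/4^i)$ time and occurs at most $2n/4^i$ times. Each of the $O(\log n)$ levels thus costs $\tilde O(n^2B)$ in total.

**Theorem 11.** *Given $p$, $r$ and $\theta$ at each update, invariant (R) can be maintained through $2n$ updates in $\tilde O(n^2B)$ total time.*

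## 6 Elimination and inversion

By Proposition 1 and Theorems 7 and 11, up to $2n$ updates starting from the identity, interleaved with $O(n)$ solves, take $\tilde O(n^3L)$ time. We now express elimination in this way. Let $A$ be any integer $n\times n$ matrix with entries bounded by $2^L$. It may be singular, and a rectangular matrix is padded with zeros.

**Gaussian elimination.** Suppose that pivots $(i_1,j_1),\dots,(i_t,j_t)$ have been chosen, and let $I_t$ and $J_t$ list their rows and columns. Elimination has then produced the Schur complement
$$A_t=A-A[\cdot,J_t]\,A[I_t,J_t]^{-1}A[I_t,\cdot],$$
which vanishes on these rows and columns. We never form it. Instead, we maintain the matrix $W_t$ obtained from the identity by replacing column $i_u$ with $A[\cdot,j_u]$ for each $u\le t$. It is nonsingular because $A[I_t,J_t]$ is. The solution of $W_tz=A[\cdot,j]$ satisfies
$$z[I_t]=A[I_t,J_t]^{-1}A[I_t,j],\qquad z[i]=A_t[i,j]\quad(i\notin I_t). \tag{11}$$
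So one solve returns any column of $A_t$.

We scan the columns from left to right and skip those that are zero in the current $A_t$, since they stay zero. In a nonzero column $j$, we choose a nonzero entry $(i,j)$ as pivot. It may be the first, the last, or one of largest absolute value. Then
$$W_{t+1}=W_t+(A[\cdot,j]-\mathbf e_i)\,\mathbf e_i^{\mathsf T},$$
where $\mathbf e_i$ is a unit vector. This is one update, with $L+1$ in place of $L$.

A second pass over $A^{\mathsf T}$, using the transposed pivots in the same order, returns the pivot rows. Together, the passes give
$$A=\sum_{t=1}^{\operatorname{rank}A}\frac{A_{t-1}[\cdot,j_t]\;A_{t-1}[i_t,\cdot]}{A_{t-1}[i_t,j_t]},$$
which is the LU factorization with the chosen row and column permutations.

**Inverse and echelon forms.** Let $W$ be the last matrix of the first pass. If $A$ is nonsingular, then $W$ is $A$ with its columns permuted, and $n$ solves give $A^{-1}$. In general, the vectors $(W^{-1}A[\cdot,j])[I_t]$, with $t=\operatorname{rank}A$, are the columns of the nonzero part of the reduced row echelon form.

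Pivoting on the last nonzero entry gives a reduced decomposition $R=AV$ over $\mathbb Q$ in the sense of persistence [8]. When column $j$ is scanned, take $R[\cdot,j]=A_t[\cdot,j]$ and $V[\cdot,j]=\mathbf e_j-\sum_uz[i_u]\mathbf e_{j_u}$, with $z$ as in (11).

**Orthogonalization.** If the columns of the unpadded input $A$ are independent, stack $A^{\mathsf T}A$ on top of $A$ and eliminate with diagonal pivots. The entries have $O(L+\log n)$ bits. By the formula for the Schur complement, the lower part of the $t$-th pivot column is $A[\cdot,t]$ minus its orthogonal projection onto the earlier columns. This is the $t$-th Gram–Schmidt vector.

Reducing all $O(n^2)$ output fractions to lowest terms takes $\tilde O(n^2B)$ time. We obtain our main result.

**Theorem 12.** *Let $A$ be an integer matrix with at most $n$ rows and columns and entries of absolute value at most $2^L$. Each of the following can be computed exactly and deterministically in $\tilde O(n^3L)$ bit operations:*

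- *the inverse, if $A$ is nonsingular;*
- *an LU factorization with partial pivoting;*
- *the reduced row echelon form, and a reduced decomposition $R=AV$;*
- *the unnormalized Gram–Schmidt vectors, if the columns of $A$ are independent.*

**Longer update sequences.** To start from an arbitrary nonsingular $A$, run the first pass. It leaves the data structure holding a column permutation of $A$ after $n$ updates, and later operations are translated through this permutation. After every $n$ further updates, we start again from the current matrix.

**Theorem 13.** *Starting from any nonsingular matrix, $t$ updates as in Section 2.1 can be processed online and deterministically in $\tilde O((n+t)n^2L)$ bit operations, including preprocessing. The determinant is maintained, and each exact solve takes $\tilde O(n^2L)$ bit operations.*

**Remark 14.** The bounds for inversion, LU factorization and solves are optimal up to logarithmic factors, for output in binary. Let $T$ be lower bidiagonal with $1$ on the diagonal and $-2^L$ below it. Then $T^{-1}[i,j]=2^{L(i-j)}$ for $i\ge j$. So $T^{-1}$ has $\Omega(n^3L)$ bits, and its first column has $\Omega(n^2L)$ bits. The upper triangular factor of $\left(\begin{smallmatrix}T&I\\ I&0\end{smallmatrix}\right)$ under diagonal pivoting contains $T^{-1}$.

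**Remark 15.** Consider a linear program $\min\{c^{\mathsf T}x: Mx=f,\ x\ge0\}$ with $n$ variables, $L$-bit integer data, $M$ of full row rank, and a given feasible basis. Let $A$ consist of the rows of $M$ and the rows $\mathbf e_j^{\mathsf T}$ for nonbasic $j$. The vertex, the reduced costs and an edge direction each take one solve, and a pivot replaces one row of $A$. So $t$ exact simplex pivots under Dantzig's or Bland's rule take $\tilde O((n+t)n^2L)$ bit operations.

## 7 Conclusion

We have shown that exact elimination over the integers costs, up to logarithmic factors, no more than the worst-case size of its output. The deterministic bit complexities are:

- Inverse, LU factorization, echelon form and Gram–Schmidt vectors: $\tilde O(n^3L)$;
- Rank-one update: $\tilde O(n^2L)$ amortized;
- Exact solve with the current matrix: $\tilde O(n^2L)$.

Our elimination reads only one row and one column of each Schur complement, so it does not cover complete pivoting. We do not know whether that rule can be followed within the same bound.

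## A Cholesky factorization in fixed point

*Proof of Proposition 8.* Put $\varepsilon=2^{-\gamma}$. Choose a power of two $\eta=2^{-O(\gamma)}$ such that the entries of $K$ are multiples of $\eta^2$ and
$$3\eta\sqrt{\|K\|+1}\le\varepsilon/\rho .$$
Set $K_1=K$. At step $t$, let $\kappa_t=K_t[j_t,j_t]$ be the largest diagonal entry at an unused index. Let the $t$-th column $C_t$ of $C$ approximate $K_t[\cdot,j_t]/\sqrt{\kappa_t}$ entrywise within $\eta$, using multiples of $\eta$ and zeros at previously used indices. Compute $K_t-C_tC_t^{\mathsf T}$ exactly, and obtain $K_{t+1}$ by setting its row and column $j_t$ to zero. Let $E_t$ collect the entries discarded before step $t$, so that
$$K-E_t=\sum_{u<t}C_uC_u^{\mathsf T}+K_t .$$

We claim that every discarded entry has absolute value at most $\varepsilon/\rho$. Assume this before step $t$. Each position contributes to $E_t$ at most once, so $\|E_t\|\le\varepsilon$. The eigenvalues of $K-E_t$ therefore lie in $[\varepsilon,\|K\|+1]$. The earlier columns of $C$ are triangular on the used indices. Hence $K_t$, restricted to the unused indices, is a Schur complement of $K-E_t$, and its eigenvalues lie in the same interval.

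In particular, $\varepsilon\le\kappa_t\le\|K\|+1$, and the entries of $K_t[\cdot,j_t]/\sqrt{\kappa_t}$ are at most $\sqrt{\kappa_t}$ in absolute value. The entries discarded at step $t$ are then at most $2\eta\sqrt{\kappa_t}+\eta^2\le\varepsilon/\rho$. This proves the claim and item 1. It also shows that all numbers have $O(\gamma)$ bits, which gives the time bound.

Diagonal entries only decrease, so $\kappa_1\ge\kappa_2\ge\cdots$. Since $\eta\le\sqrt{\kappa_t}/2$, the entries of $C_t$ are at most $2\sqrt{\kappa_t}$ in absolute value, and $C_t[j_t]\ge\sqrt{\kappa_t}/2$. The principal minor of $CC^{\mathsf T}$ on $j_1,\dots,j_t$ equals $\prod_{u\le t}C_u[j_u]^2\ge(\kappa_t/4)^t$. By interlacing, it is at most $\lambda_1\cdots\lambda_t$. The columns after the $t$-th have squared Frobenius norm at most $4\rho^2\kappa_t$, and item 2 follows.

Finally, $C$ is triangular up to a row permutation. Solve $CF=I$ by substitution, rounding each unknown to within $\eta'$ as it is computed. Every entry of $CF-I$ is then at most $\eta'\|C\|$ in absolute value. Since $\|C^{-1}\|\le\varepsilon^{-1/2}$,
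$$\|F-C^{-1}\|\le\varepsilon^{-1/2}\rho\,\eta'\|C\| .$$
A suitable $\eta'=2^{-O(\gamma)}$ gives the prescribed error and keeps all entries of $F$ within $O(\gamma)$ bits. ∎

## B The front at a single prime

The comparison with [8] is most direct when all moduli are powers of one prime $\mathfrak p$. Write $d_j=\mathfrak p^{\alpha_j}$ and $q_j=\mathfrak p^{\alpha'_j}$ before Step I. A homomorphism $\mathbb Z/s_i\to\mathbb Z/s_j$ can send $w_i$ to a nonzero $w_j$ exactly when $\alpha_i\le\alpha_j$ and $\alpha'_i\ge\alpha'_j$. In that case coordinate $i$ can clear coordinate $j$. The coordinates that survive all such clearing form a Pareto front, and they determine the orbit of $w$ under automorphisms. This description of orbits is classical; see Dutta and Prasad [9].

With a formal variable in place of $\mathfrak p$, a graded cyclic summand is a bar of a persistence module. Formula (3) then cuts each bar on the front in two and joins one piece to a piece of the neighboring bar, as the shift of pivots does in [8]. The two sweeps of Step I let us perform this exchange at all primes simultaneously, without knowing any of them.
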